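\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}[defi]{Remark}
\numberwithin{equation}{section}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bh}{\mathbf{h}}

\title{Almost prime $k$-tuples and the limit of the sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cP(n)$ be a product of $k$ admissible linear forms. Classical sieves give $\Omega(\cP(n))\le k\log k+O(k)$ infinitely often. We prove that $GEH$ gives $k\log k-(1-\log 2)k+o(k)$, and that no choice of sieve weights within the range of $GEH$ can do better. The obstruction is different from the parity problem: it remains in force even if the joint factorisation of any $k/\log^5k$ of the forms is completely understood. Unconditionally we obtain $k\log k+(\log 4-1)k+o(k)$.
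\end{abstract}

\section{Introduction}

\subsection{State of the art}

Consider distinct linear forms $L_i(n)=A_in+B_i$, $1\le i\le k$, with $A_i\in\mathbf N$ and $B_i\in\mathbf Z$. Write $\cP(n)$ for their product and $\nu_p$ for the number of roots of $\cP$ modulo $p$. The tuple is \emph{admissible} if $\nu_p<p$ for every prime $p$. The twin prime problem is the first open case of the following conjecture of Dickson, Hardy and Littlewood.

\begin{conj}\label{HL}
If a $k$-tuple is admissible, then $\Omega(\cP(n))=k$ for infinitely many $n$.
\end{conj}

Progress is measured by the least number $\rho_k$ such that every admissible $k$-tuple satisfies $\Omega(\cP(n))\le\rho_k$ infinitely often. Chen's method \cite{Chen} gives $\rho_2\le 3$. For large $k$ the weighted sieve \cite[Chapter 10]{HR} gives
\begin{equation}\label{classical}
\rho_k\le k\log k+O(k),
\end{equation}
and the leading term has not been lowered since. For small $k$ the bounds were improved by Diamond and Halberstam \cite{DH}, by Ho and Tsang \cite{HT} following Heath-Brown \cite{HB}, by Maynard \cite{M1,M2}, and by Lewulis \cite{L1}. The last of these papers also brought in the generalised Elliott--Halberstam conjecture. Table A shows the bounds as they stood after \cite{L1}; further numerical work appears in \cite{L2}.

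\begin{center}
Table A.\\[1mm]
\begin{tabular}{|l|c|c|c|c|c|c|c|c|}\hline
$k$&3&4&5&6&7&8&9&10\\\hline
unconditionally&7&11&14&18&22&26&30&34\\\hline
on $GEH[2/3]$&7&10&13&17&20&24&28&32\\\hline
\end{tabular}
\end{center}

Two questions arise from \cite{L1}. The first is what the whole of $GEH$ implies, since the method of that paper gains little from exponents above $2/3$. The second is where the sieve ends. It is examined there numerically, for particular families of weights.

For gaps between primes both questions have been answered. On $GEH$ the gap is at most $6$ infinitely often, and the parity problem prevents any improvement by sieving \cite{Pol}. Parity cannot explain \eqref{classical}, because every pattern of parities is compatible with $\Omega(\cP(n))\le 2k$. Recent preprints such as \cite{OAI,Hug} overcome the parity problem in several questions about two linear forms, so one may also ask whether results of that kind could help. We answer these questions for large $k$, with an error of $o(k)$.

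\subsection{Distributional claims on arithmetic functions}

For an arithmetic function $\gamma$ put
\[
\Delta(\gamma;x,q)=\max_{y\le x}\max_{(a,q)=1}\Bigg|\sum_{\substack{n\le y\\ n\equiv a \bmod q}}\gamma(n)-\frac1{\varphi(q)}\sum_{\substack{n\le y\\ (n,q)=1}}\gamma(n)\Bigg|.
\]
The next conjecture goes back to \cite{BFI}. We use it in the form given in \cite{L1}.

\begin{conj}[{$GEH[\theta]$}]
Fix $\theta\in(0,1)$ and $\varepsilon,A,C>0$. Let $\gamma_1,\gamma_2$ be supported on $[M_1,2M_1]$ and $[M_2,2M_2]$, where $M_1,M_2\gg x^{\varepsilon}$ and $M_1M_2\asymp x$, and let $|\gamma_j(n)|\ll(\tau(n)\log x)^{O(1)}$. Suppose that $\gamma_2$ satisfies the Siegel--Walfisz condition. Then
\[
\sum_{q\le x^\theta}\tau(q)^C\Delta(\gamma_1*\gamma_2;x,q)\ll x\log^{-A}x .
\]
\end{conj}

We shall only take $\gamma_2$ to be the indicator of the primes in an interval, for which the Siegel--Walfisz condition is a theorem. Motohashi \cite{Mot} proved $GEH[\theta]$ for all $\theta<1/2$. It is shown in \cite{Pol} that $GEH[\theta]$ implies the corresponding estimate for the primes.

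To discuss the limit of the sieve we must say which weights are allowed. Put $\cN=(N,2N]\cap\mathbf Z$. We regard $\bn=(n_1,\dots,n_k)\in\cN^k$ as a possible factorisation of the $k$ forms.

\begin{defi}\label{def}
A \emph{test function of level $\theta$} is a function on $\cN^k$ of the shape
\[
G(\bn)\prod_{i=1}^k\one_{d_i\mid n_i},\qquad d_1\cdots d_k\le N^\theta .
\]
Here $G$ is any real function that depends only on the $N^{1/k^2}$-smooth parts of $n_1,\dots,n_k$ and on the numbers $n_i$ with $i\in I$, for some set $I$ of at most $k/\log^5k$ indices. We write $\cW_\theta$ for the linear span of the test functions of level $\theta$.
\end{defi}

A sieve proof of $\rho_k\le\rho$ chooses a weight $w$ such that $w(\bn)\le0$ whenever $\Omega(n_1\cdots n_k)>\rho$. It then shows that $\sum_n w(L_1(n),\dots,L_k(n))$ has a positive main term. That main term is the average of $w$ over independent integers, adjusted by local conditions at small primes, and such conditions can be absorbed into $G$. On $GEH$ one may examine the factorisation of a single form, together with divisors of the other forms whose product is less than $N$. So by a sieve argument based on $GEH$ we mean the choice of such a $w\in\cW_1$ with positive average. This includes weighted sieves, multidimensional Selberg sieves, extended supports, and weights not built from squares at all. Definition \ref{def} allows much more, since those arguments need only $|I|\le1$.

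\subsection{The main result and key ingredients of its proof}

\begin{theorem}[Main Theorem]\label{MAIN}
Fix $\theta>0$ and $\varepsilon>0$, and let $k\ge k_0(\theta,\varepsilon)$.
\begin{enumerate}
\item Suppose that $\theta\le1$ and that $GEH[\theta']$ holds for every $\theta'<\theta$. Then
\[
\rho_k\le k\Big(\log\frac{2k}{\theta}-1+\varepsilon\Big).
\]
\item Let $N$ be sufficiently large and put
\[
\cG=\Big\{\bn\in\cN^k:\ \Omega(n_1\cdots n_k)\le k\Big(\log\frac{2k}{\theta}-1-\varepsilon\Big)\Big\}.
\]
There is a function $\mathcal D\colon\cN^k\to[0,2]$ that vanishes on $\cG$ and satisfies
\[
\sum_{\bn\in\cN^k}\mathcal D(\bn)w(\bn)=\sum_{\bn\in\cN^k}w(\bn)\qquad\text{for all }w\in\cW_\theta .
\]
In particular, if $w\in\cW_\theta$ and $w\le0$ outside $\cG$, then $\sum_{\bn}w(\bn)\le0$.
\end{enumerate}
\end{theorem}

The first part says that $\rho_k\le k\log k+(c+o(1))k$ with $c$ as follows.

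\begin{center}
Table B.\\[1mm]
\begin{tabular}{|l|c|c|c|}\hline
hypothesis&none&$GEH[2/3]$&$GEH[\theta]$ for all $\theta<1$\\\hline
$c$&$0.386\ldots$&$0.098\ldots$&$-0.306\ldots$\\\hline
\end{tabular}
\end{center}

The second part is unconditional and has no error term. It plays the role that Selberg's examples play in the parity problem. With $\theta=1$ it shows that $k\log(2k)-k+o(k)$ is exactly what a sieve argument can extract from $GEH$. It shows that complete information on any $k/\log^5k$ of the forms at a time, parities included, would not change this. Since $\theta$ is arbitrary, it also shows that no level of distribution $N^{O(1)}$ lets the sieve lower the leading term in \eqref{classical}.

We should say plainly what is not proved. We do not obtain $\rho_k=o(k\log k)$; the theorem shows that this needs information of another kind. We have not computed $k_0$, so we claim no new entry in Table A. For $\theta<1$ the second part does not cover arguments that mix $GEH[\theta]$ with divisor sums of level close to $N$. Hence only the last constant in Table B is claimed to be final.

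Both parts come from one extremal problem. In the variable $u=k\log p/\log N$, the small prime factors of $\cP(n)$ have density $k\,du/u$. We show that thinning this density by the factor $(1-\beta(u))^2$ uses up an amount $2\int\beta(u)^2\,du$ of the level. The best choice at level $\theta$ is
\[
\beta(u)=\frac1{1+2u/\theta}.
\]

For the first part we use Selberg's sieve. In \cite{M2,L1} the diagonalising variables depend on the sizes of their indices. Ours depend on the size of each prime factor of the index. The shape of $\beta$ recalls the function $1/(1+At)$ of Maynard \cite{M3}, which is there applied to each form rather than to each prime. Our weights involve only primes below $N^{1/\sqrt k}$, so the large prime factors can be counted separately at any level of distribution.

For the second part we add primes to $\bn$ at random. The expected value of $w$ becomes a polynomial in the numbers of primes added, as in the symmetrisation of Minsky and Papert \cite{MP}. Lagrange interpolation then shows that $\cG$ carries a tiny share of $\sum|w|$. With primes of one size only, this is a form of Selberg's model problem \cite{Sel}. Brady \cite{Bra} studied that problem to obtain lower bounds for sifting limits, and a parallel problem on limited independence is treated in \cite{PYY}. These are the closest earlier works known to us. Our interpolation nodes follow the limiting distribution of the zeros of Charlier polynomials (cf.\ \cite{KV}). The final duality step is standard; see \cite{Sel,FM}.

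\subsection{Notation}

Throughout, $p$ is a prime. The functions $\Omega$ and $\omega$ count prime factors with and without multiplicity, and $\tau$, $\varphi$, $\mu$ have their usual meanings. We also use the following conventions.
\begin{itemize}
\item An integer is \emph{$z$-rough} if it has no prime factor $p\le z$. The \emph{$z$-smooth part} of $n$ is its largest divisor composed of such primes.
\item $\Phi(x,z)$ is the number of $z$-rough integers in $(x,2x]$, and $V(z)=\prod_{p\le z}(1-1/p)$.
\item $t_p=\log p/\log N$ and $x_+=\max(x,0)$.
\end{itemize}
Fixed parameters are chosen first, then $k$ is taken large, and $N$ tends to infinity last. From now on, outside Lemma \ref{FL} and \eqref{rough},
\[
T=k^{-1/2},\qquad z=N^T .
\]

\subsection{Constructing the sieve}

Let $\theta\le1$ and fix $0<\eta<\theta/20$. Let $k$ be large in terms of $\theta,\eta$, and let $\kappa>0$ be small in terms of $\theta,\eta,k$. Put
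\[
\vartheta=\frac\theta2-3\eta,\qquad R=N^\vartheta,\qquad z_0=N^\kappa,\qquad K=\frac{k}{\vartheta-2\eta}.
\]
Let $\cA$ be the set of $n\in\cN$ for which $\cP(n)$ is $z_0$-rough, and put
\[
\fV=\prod_{p\le z_0}\Big(1-\frac{\nu_p}p\Big)\gg_k(\log N)^{-k}.
\]
For large $N$ we have $\nu_p=k$ for all $p>z_0$. For such $p$ define
\[
g(p)=\frac{k}{p-k},\qquad \beta(p)=\frac1{1+Kt_p},\qquad
\psi_p(n)=\begin{cases}-1,&p\mid\cP(n),\\ g(p),&\text{otherwise,}\end{cases}
\]
and extend these multiplicatively to square-free $r$. Let $f$ equal $1$ on $[0,\vartheta-\eta]$, vanish on $[\vartheta,\infty)$, and be linear in between.

\begin{defi}[Sieve weights]
With $r$ running over the square-free products of primes from $(z_0,z]$, put
\[
y_r=\beta(r)f\Big(\frac{\log r}{\log N}\Big),\qquad \Lambda(n)=\sum_r y_r\psi_r(n).
\]
\end{defi}

Since $\psi_p(n)=g(p)-(1+g(p))\one_{p\mid\cP(n)}$, we have $\Lambda(n)=\sum_{d\mid\cP(n)}\lambda_d$, where
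\begin{equation}\label{lam}
\lambda_d=\mu(d)\prod_{p\mid d}(1+g(p))\sum_{r:\,d\mid r}y_r\,g(r/d),\qquad
|\lambda_d|\le\prod_{z_0<p\le z}(1+g(p))\le\kappa^{-2k}.
\end{equation}
The $\lambda_d$ are supported on $d\le R$ composed of primes from $(z_0,z]$. We put
\[
J=\sum_r y_r^2\,g(r)\ge1 .
\]

\subsection{Sketch of the proof}

Let $S_0=\sum_{n\in\cA}\Lambda(n)^2$. Define $S_1,S_2,S_3$ in the same way, with each term multiplied by the number of primes $p\mid\cP(n)$ in the ranges $(z_0,z]$, $(z,N^\eta]$ and $(N^\eta,\infty)$ respectively. The first part of Theorem \ref{MAIN} rests on two estimates, in which the implied constants are absolute.

\begin{prop}\label{P1}
We have $S_0=(1+O(1/k))N\fV J$ and
\[
S_1\le kN\fV J\big(\log(KT)-1+\eta\big),\qquad S_2\le kN\fV J\big(\log(\eta/T)+\eta\big).
\]
\end{prop}

\begin{prop}\label{P2}
Assume $GEH[\theta-\eta]$. Then $S_3\le kN\fV J\big(\log(1/\eta)+O(\eta)\big)$.
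\end{prop}

For the second part, call a set $\mathcal B\subset\cN^k$ \emph{negligible} if
\[
\sum_{\bn\in\mathcal B}|w(\bn)|\le\frac1k\sum_{\bn\in\cN^k}|w(\bn)|\qquad\text{for all }w\in\cW_\theta .
\]
We shall cover $\cG$ by two negligible sets. Put
\[
\cG_0=\{\bn\in\cN^k:\ \Omega(n_1\cdots n_k)\le2k\log k\}.
\]
An integer whose $z$-smooth part exceeds $N^{k^{-1/4}}$ has at least $k^{1/4}$ prime factors. Hence, for $\bn\in\cG_0$,
\begin{equation}\label{heavy}
\#\{i:\ \text{the $z$-smooth part of $n_i$ exceeds }N^{k^{-1/4}}\}\le2k^{3/4}\log k .
\end{equation}

Given $0<u_0<1\le b$ and $Q\in\mathbf N$, put $v=Q^{-1}\log(b/u_0)$ and $u_j=u_0e^{jv}$. For $0\le j<Q$, the $j$-th \emph{bin} is the set of primes in $(N^{u_j/k},N^{u_{j+1}/k}]$. Define $x_j=x_j(\bn)$ by saying that $n_1\cdots n_k$ has exactly $kvx_j$ prime factors in the $j$-th bin, counted with multiplicity. The \emph{cost} of $\bn$ is
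\[
\mathcal C(\bn)=2v\sum_{j<Q}u_j\big(1-\sqrt{x_j}\big)_+^2 .
\]

\begin{prop}\label{P3}
Fix $\theta>0$, $u_0$, $b$ and $\delta\in(0,1/4)$, and then fix a sufficiently large $Q$. For large $k$ and $N$, the set of $\bn\in\cG_0$ with $\mathcal C(\bn)>\theta+9\delta b$ is negligible.
\end{prop}

\begin{prop}\label{P4}
For each $\varepsilon>0$ there are $C$ and $k_1$ with the following property. Let $k\ge k_1$, $\theta>0$ and $\max(1,C\theta)\le b\le k^{2/5}$, and let $N$ be large. Then the set of $\bn\in\cG_0$ for which $n_1\cdots n_k$ has fewer than $k(\log(k/b)-\varepsilon)$ prime factors above $N^{b/k}$, counted with multiplicity, is negligible.
\end{prop}

\section{Lemmata}

\subsection{Sieve estimates}

We quote the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}.

\begin{lemma}\label{FL}
Let $(a_m)$ be a finitely supported non-negative sequence. Let $g_0$ be multiplicative with $0\le g_0(p)\le\min(k,p-1)/p$, and write $\sum_{e\mid m}a_m=g_0(e)X+r_e$. Then for $z\ge2$ and $s\ge1$,
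\[
\sum_{m\ z\text{-rough}}a_m=X\prod_{p\le z}(1-g_0(p))\big(1+O_k(e^{-s})\big)+O\Big(\sum_{e\le z^s}|r_e|\Big),
\]
where $e$ runs over square-free products of primes $p\le z$.
\end{lemma}

The case $k=1$ gives, with absolute constants,
\begin{equation}\label{rough}
\begin{aligned}
\Phi(x,z)&=xV(z)\big(1+O(e^{-s/2}+x^{-1/3})\big)&&\text{for }x=z^s,\ s\ge2,\\
\Phi(x,z)&\ll xV(z)&&\text{for all }x\ge1 .
\end{aligned}
\end{equation}

For $z$-rough $m$, let $F(m)$ be the number of primes $p>N^\eta$ dividing $m$. For other $m$ put $F(m)=0$.

\begin{lemma}\label{LF}
Let $N^{1-\eta}\le x\le N\log N$. Then
\begin{equation}\label{Fmean}
\sum_{x<m\le2x}F(m)\le xV(z)\big(\log(1/\eta)+O(\eta)\big).
\end{equation}
If $GEH[\theta-\eta]$ holds, then for fixed $A,C$ and any interval $\mathcal I\subset[x/2,3x]$,
\begin{equation}\label{Fdist}
\sum_{q\le N^{\theta-4\eta}}\tau(q)^C\Delta(F\one_{\mathcal I};3x,q)\ll_{k,\eta,\theta,A,C} x\log^{-A}N .
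\end{equation}
\end{lemma}

\begin{proof}
As $T<\eta$, the function $F$ is the convolution of the indicator of the primes $p>N^\eta$ with the indicator of the $z$-rough numbers $m'$. By \eqref{rough} and Mertens' theorem, the primes $p\le xN^{-\eta}$ contribute at most $xV(z)(\log(1/\eta)+\eta)$ to the sum in \eqref{Fmean}, once $k$ is large. In the other terms $m'\le2N^\eta$, and they contribute
\[
\ll\frac{x}{\log N}\prod_{z<p\le2N^\eta}\Big(1-\frac1p\Big)^{-1}\ll\frac{\eta x}{\log z}\ll\eta xV(z).
\]

For \eqref{Fdist}, note that $N^{\theta-4\eta}\le x^{\theta-\eta}N^{-\eta}$. The terms with $m'=1$ are primes, and are covered by the estimate for primes that follows from $GEH[\theta-\eta]$. The factor $\tau(q)^C$ is inserted by Cauchy's inequality and the trivial bound. In the other terms both $p$ and $m'$ exceed $N^T$. We split them into $O(\log N)$ dyadic boxes and apply $GEH[\theta-\eta]$ to each.
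\end{proof}

In the next lemma and in Subsections 3.1 and 3.2, $\E$ denotes the mean of a periodic function of $n$ over a period.

\begin{lemma}\label{Ldiag}
We have $\E\Lambda^2=J$, and $\E(\Lambda^2\one_{p\mid\cP})=kJ/p$ for $p>z$. Moreover,
\[
\sum_{z_0<p\le z}\E(\Lambda^2\one_{p\mid\cP})\le kJ\big(\log(KT)-1+O_{\eta,\theta}(T\log k)\big).
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem the $\psi_p$ are independent. They have mean $0$ and variance $g(p)$. This gives the first two claims.

Put $Z=\sum_r\beta(r)^2g(r)$. Choose $r$ at random with probability $\beta(r)^2g(r)/Z$, and let $t=\log r/\log N$. The events $p\mid r$ are independent and have probability at most $\beta(p)^2g(p)$. So the mean of $t$ is at most
\[
k\int_0^\infty\frac{ds}{(1+Ks)^2}+o(1)=\vartheta-2\eta+o(1),
\]
and its variance is at most $T$ times its mean. Since $J/Z$ is the mean of $f(t)^2$, Chebyshev's inequality gives
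\begin{equation}\label{JZ}
J\ge Z\big(1-O_\eta(T)\big).
\end{equation}

Let $z_0<p\le z$. If $p\mid\cP(n)$, then $\Lambda(n)=\sum_{p\nmid r}(y_r-y_{rp})\psi_r(n)$. Also $|y_r-y_{rp}|\le\beta(r)(1-\beta(p)+t_p/\eta)$. Therefore
\[
\E(\Lambda^2\one_{p\mid\cP})=\frac kp\sum_{p\nmid r}g(r)(y_r-y_{rp})^2\le\frac{kZ}p\Big(\frac{Kt_p}{1+Kt_p}+\frac{t_p}\eta\Big)^2 .
\]
We sum over $p$ by Mertens' theorem and use
\[
\int_0^T\Big(\frac{Ks}{1+Ks}\Big)^2\frac{ds}s=\log(1+KT)-1+\frac1{1+KT}.
\]
As $1/(KT)\le T$, the sum is at most $kZ(\log(KT)-1+O_\eta(T))$. Now apply \eqref{JZ}.
\end{proof}

\subsection{Two interpolation inequalities}

For a finite set $Y\subset\mathbf Z$ and $h\in Y$, let
\[
\ell_h(X)=\prod_{h'\in Y\setminus\{h\}}\frac{X-h'}{h-h'}.
\]
Every polynomial $P$ of degree less than $|Y|$ satisfies $P=\sum_{h\in Y}P(h)\ell_h$. The factor $2$ in the size of the set $Y$ below is what makes Theorem \ref{MAIN} sharp.

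\begin{lemma}\label{nodes}
Let $r,\delta>0$ and $r+\delta\le1$. There is $c=c(r,\delta)>0$ with the following property. For every large $M$ there is a set $Y$ of $\lfloor2r^2M\rfloor$ integers in $[(1-r)^2M,4M]$ such that
\[
|\ell_h(h^*)|\,\frac{M^{h^*}}{h^*!}\le e^{-cM}\,\frac{M^h}{h!}
\]
for all $h\in Y$ and all integers $0\le h^*\le(1-r-\delta)^2M$.
\end{lemma}

\begin{proof}
Take $2/\pi$ times area measure on the disc $|\zeta-1|\le r$ in $\mathbf C$, and let $\varpi$ be its image under $\zeta\mapsto|\zeta|^2$. This measure has mass $2r^2$ and support $\Sigma=[(1-r)^2,(1+r)^2]$. Its density at $x$ is $1/\pi$ times the angle of the arc in which the circle $|\zeta|^2=x$ meets the disc. The disc lies in the right half-plane, so the density is at most $1$. Put
\[
\Gamma(x)=\int\log|x-\xi|\,d\varpi(\xi),\qquad H(x)=\Gamma(x)-x\log x+x .
\]
We claim that the continuous function $H$ is constant on $\Sigma$ and strictly increasing on $[0,(1-r)^2]$.

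Writing $\zeta=1+\sqrt s\,e^{i\phi}$, we get $\Gamma=2\int_0^{r^2}\Gamma_s\,ds$, where
\[
\Gamma_s(x)=\frac1{2\pi}\int_0^{2\pi}\log\big|x-1-s-2\sqrt s\cos\phi\big|\,d\phi .
\]
With $X=x-1-s$, this classical integral equals $\log\sqrt s$ if $X^2\le4s$, and $\log\frac12(|X|+\sqrt{X^2-4s})$ otherwise. We have
\[
X^2-4s=(s_0-s)(s_1-s),\qquad s_0=(1-\sqrt x)^2,\quad s_1=(1+\sqrt x)^2 .
\]
Since $s<1\le s_1$, this is positive exactly when $s<s_0$, and then $X$ has the sign of $x-1$. Hence
\[
\Gamma'(x)=2\operatorname{sgn}(x-1)\int_0^{\min(s_0,r^2)}\frac{ds}{\sqrt{(s_0-s)(s_1-s)}}.
\]
The integral over the whole of $[0,s_0]$ equals
\[
\log\frac{\sqrt{s_1}+\sqrt{s_0}}{\sqrt{s_1}-\sqrt{s_0}}=\frac12|\log x| .
\]
On $\Sigma$ we have $s_0\le r^2$, so $\Gamma'(x)=\log x$. For $0<x<(1-r)^2$ the integral is incomplete, so $\Gamma'(x)>\log x$. This proves the claim.

For $1\le l\le2r^2M$ define $\xi_l\in\Sigma$ by $\varpi([0,\xi_l])=l/M$. The density bound gives $\xi_{l+1}-\xi_l\ge1/M$. So the integers $\lceil M\xi_l\rceil$ are distinct, and we let $Y$ consist of them. Uniformly for integers $0\le m\le4M$,
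\begin{equation}\label{riemann}
\frac1M\sum_{h'\in Y\setminus\{m\}}\log\frac{|m-h'|}M=\Gamma(m/M)+o(1)\qquad(M\to\infty).
\end{equation}
Indeed, this is clear if $\log|\cdot|$ is replaced on both sides by $\log\max(|\cdot|,\epsilon)$ with $\epsilon$ fixed. That replacement changes each side by $O(\epsilon\log(1/\epsilon))$, because the nodes are distinct integers and $\varpi$ has density at most $1$.

Apply \eqref{riemann} with $m=h^*$ and $m=h$, and note that $|h^*-h|\asymp M$. Together with Stirling's formula this gives
\[
|\ell_h(h^*)|\,\frac{M^{h^*}/h^*!}{M^h/h!}=\exp\Big(M\big(H(h^*/M)-H(h/M)+o(1)\big)\Big).
\]
The point $h/M$ is within $1/M$ of $\Sigma$. By the claim, we may take $c$ to be half of $H((1-r)^2)-H((1-r-\delta)^2)$.
\end{proof}

The second inequality is cruder, but holds on any product space.

\begin{lemma}\label{lowdeg}
On a product of $k$ finite probability spaces, let $w$ be a sum of functions that each depend on at most $D\ge1$ coordinates. Let $\xi_i\ge0$ depend only on the $i$-th coordinate and satisfy $\E\xi_i^2\le\sigma^2$, where $\sigma>0$. For $0<\delta\le1$, let $\mathcal E$ be the event $\sum_i\xi_i\le\sum_i\E\xi_i-2\delta\sigma k$. Then
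\[
\E(|w|\one_{\mathcal E})\le(2e/\delta)^De^{-\delta^2k/2}\,\E|w| .
\]
\end{lemma}

\begin{proof}
Let $\mathcal T_x$ be the Markov operator that keeps each coordinate with probability $x$ and resamples it otherwise, independently. It is self-adjoint. At each point, $\mathcal T_xw$ is a polynomial in $x$ of degree at most $D$, and $\mathcal T_1w=w$. Interpolation at the points $x_l=\delta l/D$ gives $w=\sum_{l=0}^Dc_l\mathcal T_{x_l}w$ with
\[
\sum_l|c_l|\le\sum_l\frac{(D/\delta)^D}{l!\,(D-l)!}\le(2e/\delta)^D .
\]
Thus $\E(|w|\one_{\mathcal E})\le\sum_l|c_l|\,\E(|w|\,\mathcal T_{x_l}\one_{\mathcal E})$. It remains to show that $\mathcal T_x\one_{\mathcal E}\le e^{-\delta^2k/2}$ everywhere when $x\le\delta$.

Let $\zeta_i$ be the new value of $\xi_i$ if the $i$-th coordinate is resampled, and $0$ if it is kept. The $\zeta_i$ are independent and non-negative, with $\E\zeta_i\ge\E\xi_i-\delta\sigma$ and $\E\zeta_i^2\le\sigma^2$. If the new point lies in $\mathcal E$, then $\sum_i(\zeta_i-\E\zeta_i)\le-\delta\sigma k$. Non-negativity gives $\E e^{-t(\zeta_i-\E\zeta_i)}\le e^{t^2\sigma^2/2}$ for $t\ge0$. Markov's inequality with $t=\delta/\sigma$ finishes the proof.
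\end{proof}

\section{Proofs of Propositions \ref{P1}--\ref{P4}}

\subsection{Proof of Proposition \ref{P1}}

\begin{proof}
Let $q\le R^2N^\eta$ be a square-free product of primes above $z_0$. Lemma \ref{FL} with $z_0$ in place of $z$ and $s=\eta/\kappa$ gives
\[
\#\{n\in\cA:\ q\mid\cP(n)\}=N\fV\,\frac{k^{\omega(q)}}q\big(1+O_k(e^{-\eta/\kappa})\big)+O(N^{\eta+o(1)}).
\]
We expand $\Lambda^2$ and use this with $q=[d,e]$ for $S_0$, and with $q=[d,e,p]$ for $S_1$ and $S_2$. The main terms add up to $N\fV\,\E\Lambda^2$ and $N\fV\sum_p\E(\Lambda^2\one_{p\mid\cP})$ respectively.

The second error term contributes $O(R^2N^{2\eta+o(1)})=O(N^{1-\eta})$. By \eqref{lam}, the first contributes
\[
\ll_k N\fV e^{-\eta/\kappa}\kappa^{-4k}\prod_{z_0<p\le N}\Big(1+\frac{7k}p\Big)\ll_k N\fV e^{-\eta/\kappa}\kappa^{-11k}.
\]
This is at most $N\fV/k$ when $\kappa$ is small. As $J\ge1$, the proposition follows from Lemma \ref{Ldiag} and Mertens' theorem.
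\end{proof}

\subsection{Proof of Proposition \ref{P2}}

\begin{proof}
On $\cA$ both $\Lambda(n)$ and $\Omega(\cP(n))$ are bounded independently of $N$. Only $O(N/z_0+\sqrt N)$ elements of $\cA$ have $\cP(n)$ not square-free. Hence
\begin{equation}\label{sqfree}
\sum_{\substack{n\in\cA\\ \mu(\cP(n))=0}}\Lambda(n)^2\,\Omega(\cP(n))=o(N\fV).
\end{equation}

Write $L_i(n)=am$, where $a$ is the $z$-smooth part. Then $S_3$ is the sum of $\Lambda(n)^2F(m)$ over all $i$ and $n\in\cA$. By \eqref{sqfree} we may suppose that $a$ is square-free. If $a>N^\eta$, then $a$ has at least $\eta/T$ prime factors, while $F(m)\le2/\eta$. Such terms contribute at most $2T\eta^{-2}S_1$ in total. For large $k$ this is at most $\eta kN\fV J$.

Now fix $i$ and a square-free $a\le N^\eta$ composed of primes from $(z_0,z]$. Put $x=A_iN/a$ and $\cP_i=\cP/L_i$. The integers $n\in\cN$ with $a\mid L_i(n)$ correspond to the integers $m$ in an interval $\mathcal I=(x+O(1),2x+O(1)]$ that satisfy $am\equiv B_i\bmod A_i$. By admissibility this is a reduced class. Put
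\[
X_a=\frac1{\varphi(A_i)}\sum_{m\in\mathcal I}F(m).
\]

Let $g_i$ be the multiplicative function for which $g_i(p)$ is the proportion of roots of $\cP_i$ among the classes $n\bmod p$ with $p\nmid L_i(n)$. Then $g_i(p)\le\nu_p/p$. Let $q$ be square-free, coprime to $a$, and composed of primes $p\le z$. For $z$-rough $m$, the condition $q\mid\cP_i(n)$ says that $m$ lies in one of
\[
g_i(q)\varphi(A_iq)/\varphi(A_i)\le k^{\omega(q)}
\]
reduced classes modulo $A_iq$. Every $z$-rough number is coprime to $A_iq$. So \eqref{Fdist} gives, for any fixed $A$,
\[
\sum_{n:\ q\mid\cP_i(n)}F(m)=g_i(q)X_a+r_q,\qquad \sum_{q\le R^2N^\eta}|r_q|\ll\frac{N}{a\log^AN}.
\]

When the $z$-smooth part of $L_i(n)$ is $a$, the condition $[d,e]\mid\cP(n)$ is equivalent to $q\mid\cP_i(n)$ with $q=[d,e]/([d,e],a)$. Each $q$ arises from at most $3^{\omega(q)}4^{\omega(a)}=O_\kappa(1)$ pairs $d,e$. We expand $\Lambda^2$ and sift $\cP_i(n)$ up to $z_0$ by Lemma \ref{FL}, again with $s=\eta/\kappa$. The contribution of the pair $i,a$ to $S_3$ becomes
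\begin{equation}\label{contrib}
X_a\fV_i\Big(\E(\Lambda^2\mid\mathcal E_a)+O_k\big(4^{\omega(a)}\kappa^{-7k}e^{-\eta/\kappa}\big)\Big)+O\Big(\frac N{a\log^AN}\Big).
\end{equation}
Here $\fV_i=\prod_{p\le z_0}(1-g_i(p))$, and $\mathcal E_a$ is the event that the primes from $(z_0,z]$ dividing $L_i(n)$ are exactly those dividing $a$. We have
\[
\fV=\fV_i\,V(z_0)\frac{A_i}{\varphi(A_i)},\qquad \E\one_{\mathcal E_a}=\frac{V(z)}{\varphi(a)V(z_0)}.
\]
So \eqref{Fmean} gives
\[
X_a\fV_i\le N\fV\,\E\one_{\mathcal E_a}\big(\log(1/\eta)+O(\eta)\big).
\]
The events $\mathcal E_a$ are disjoint. Therefore the main terms of \eqref{contrib}, summed over $a$, give at most $N\fV J(\log(1/\eta)+O(\eta))$. Since $\sum_a4^{\omega(a)}/\varphi(a)\ll\kappa^{-4}$, the error terms give at most $\eta N\fV$ when $\kappa$ is small and $A>k$. It remains to sum over $i$.
\end{proof}

\subsection{Proof of Proposition \ref{P3}}

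\begin{proof}
\emph{Frames and classes.} For large $k$ all the bins lie below $z$. Given $\bn$, let $m_i$ be the $z$-smooth part of $n_i$. For each bin in which $n_i$ has exactly one prime factor, counted with multiplicity, remove that prime from $m_i$. Call the result $c_i$. We say that $i$ is \emph{light} if $c_i\le N^{k^{-1/4}}$, and \emph{heavy} otherwise.

A \emph{frame} is a set of all $\bn$ with a given set of light indices, given values of $c_i$ for light $i$, and given values of $n_i$ for heavy $i$. The frames partition $\cN^k$. Fix a frame $\mathcal F$. A \emph{slot} in the $j$-th bin is a pair $(i,j)$ such that $i$ is light and $c_i$ has no prime factor in that bin. Let $k_j$ be the number of these slots. To specify $\bn\in\mathcal F$, we choose which slots are occupied, one prime of the right bin for each occupied slot, and the $z$-rough numbers $n_i/m_i$ for light $i$. For $\bh=(h_j)_{j<Q}$, let the \emph{class} $\cK(\bh)\subset\mathcal F$ consist of the points with $h_j$ occupied slots in the $j$-th bin.

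Give $\bn\in\mathcal F$ the mass
\[
\fm(\bn)=\prod_{i\text{ light}}\frac{NV(z)}{m_i\,\Phi(N/m_i,z)}.
\]
For light $i$ we have $m_i\le c_iN^{Qb/k}\le N^{1/2}$. By \eqref{rough} each factor is $1+O(1/k)$, so $\fm(\bn)\asymp1$. Let $v_j$ be the sum of $1/p$ over the $j$-th bin, so that $v_j\to v$ as $N\to\infty$. Summing over the rough parts and then over the primes, we find
\begin{equation}\label{mass}
\fm(\cK(\bh))=C_{\mathcal F}\prod_{j<Q}\pi_j(h_j),\qquad \pi_j(h)=\binom{k_j}{h}v_j^{h},
\end{equation}
with $C_{\mathcal F}$ independent of $\bh$. The same computation describes $\fm$ conditioned on $\cK(\bh)$. The sets of occupied slots are independent and uniform. An occupied slot in the $j$-th bin holds $p$ with probability $1/(pv_j)$, independently of the others. Given all this, the rough parts are independent and uniform.

\emph{The nodes.} Suppose that $\cK(\bh^*)$ contains a point of $\cG_0$ whose cost exceeds $\theta+9\delta b$. The numbers $x_j$ are constant on this class. Put $M=kv$, and let $\mathcal J$ be the set of $j$ with $\sqrt{x_j}\le1-2\delta$. For $j\in\mathcal J$, let $r_j$ be the largest multiple of $\delta$ with $\sqrt{x_j}\le1-r_j-\delta$. For other $j$ put $r_j=0$. In both cases $r_j^2\ge(1-\sqrt{x_j})_+^2-4\delta$.

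For $j\in\mathcal J$, let $Y_j$ be the set given by Lemma \ref{nodes} for $r_j,\delta,M$, and let $\ell_{j,h}$ be its Lagrange polynomials. Since $v\sum_ju_j\le b$, we have
\begin{equation}\label{many}
\sum_{j\in\mathcal J}u_j|Y_j|\ge2kv\sum_ju_jr_j^2-Qb\ge(\theta+\delta)k-Qb .
\end{equation}

Let $j\in\mathcal J$. Then $h_j^*\le x_jM\le(1-r_j-\delta)^2M$, so every element of $Y_j$ exceeds $h^*_j$. At most $M/2$ of the $n_i$ have two or more prime factors in the $j$-th bin. With \eqref{heavy}, this gives $k(1-v)\le k_j\le k$. Consequently
\[
\pi_j(h)=\frac{M^h}{h!}\,e^{O(vM)}\qquad(0\le h\le4M),
\]
with an absolute implied constant. There are only finitely many possible values of $r_j$. So if $Q$ is large, which makes $v$ small, Lemma \ref{nodes} gives $c'=c'(\delta)>0$ such that
\begin{equation}\label{gain}
|\ell_{j,h}(h_j^*)|\,\pi_j(h_j^*)\le e^{-c'M}\pi_j(h)\qquad(j\in\mathcal J,\ h\in Y_j).
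\end{equation}

\emph{Adding primes.} Let $\mathcal H$ be the set of $\bh$ with $h_j\in Y_j\cup\{h_j^*\}$ for $j\in\mathcal J$ and $h_j=h_j^*$ otherwise. For $\bn\in\cK(\bh^*)$ and $\bh\in\mathcal H$ we define a random point $\bn^{\bh}\in\cK(\bh)$ in two stages.

In the first stage, each empty slot $(i,j)$ is assigned a prime $p_{ij}$ of the $j$-th bin, equal to $p$ with probability $1/(pv_j)$. For each light $i$ and each non-empty set $B$ of its empty slots, we choose $n_i^B$ uniformly among the elements of $\cN$ with $z$-smooth part $m_i\prod_{(i,j)\in B}p_{ij}$. We put $n_i^\emptyset=n_i$. In the second stage, we select $h_j-h_j^*$ empty slots in each bin, uniformly and independently. Each light $n_i$ is then replaced by $n_i^B$, where $B$ is the set of its selected slots.

Clearly $\bn^{\bh^*}=\bn$. By the description after \eqref{mass}, if $\bn$ is distributed as $\fm$ conditioned on $\cK(\bh^*)$, then $\bn^{\bh}$ is distributed as $\fm$ conditioned on $\cK(\bh)$.

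\emph{Interpolation.} Let $w$ be a test function with data $I,d_1,\dots,d_k$. Fix $\bn$ and the outcome of the first stage. Then $w(\bn^{\bh})$ is a function of the indicators of the selected slots, and we count the indicators on which it depends. The $N^{1/k^2}$-smooth parts do not change. At most $|I|+\theta\sqrt k$ indices $i$ lie in $I$ or have a prime factor of $d_i$ above $z$, and we include all their slots. For any other $i$, the slot $(i,j)$ matters only if $d_i$ has a prime factor in the $j$-th bin, and such a prime exceeds $N^{u_j/k}$. So $w(\bn^{\bh})$ depends on $D_j$ slots of the $j$-th bin, where
\[
\sum_ju_jD_j\le\theta k+Qb\Big(\frac k{\log^5k}+\theta\sqrt k\Big).
\]
For large $k$, comparison with \eqref{many} shows that $D_j<|Y_j|$ for some $j\in\mathcal J$.

A function of indicators is a multilinear polynomial in them. The probability that $l$ given empty slots of the $j$-th bin are all selected is $\binom{h_j-h_j^*}{l}\big/\binom{k_j-h_j^*}{l}$, which is a polynomial in $h_j$ of degree $l$. Hence the mean of $w(\bn^{\bh})$ over the second stage is a polynomial in $\bh$ of degree at most $D_j$ in $h_j$. It is therefore annihilated by one of the commuting operators
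\[
P\longmapsto P|_{h_j=h_j^*}-\sum_{h\in Y_j}\ell_{j,h}(h_j^*)\,P|_{h_j=h}\qquad(j\in\mathcal J),
\]
and so by their product. We expand the product and average over the first stage. This gives
\begin{equation}\label{identity}
w(\bn)=-\sum_{\bh\in\mathcal H\setminus\{\bh^*\}}\ \prod_{j:\,h_j\ne h_j^*}\big(-\ell_{j,h_j}(h_j^*)\big)\ \E\,w(\bn^{\bh}).
\end{equation}
By linearity, \eqref{identity} holds for all $w\in\cW_\theta$.

Take absolute values in \eqref{identity}, multiply by $\fm(\bn)$, and sum over $\cK(\bh^*)$. By \eqref{mass} and \eqref{gain},
\[
\sum_{\cK(\bh^*)}|w|\,\fm\le\sum_{\bh\in\mathcal H\setminus\{\bh^*\}}\ \prod_{j:\,h_j\ne h_j^*}\frac{|\ell_{j,h_j}(h_j^*)|\,\pi_j(h_j^*)}{\pi_j(h_j)}\sum_{\cK(\bh)}|w|\,\fm\le e^{-c'M}\sum_{\mathcal F}|w|\,\fm .
\]
A frame has at most $(k+1)^Q$ classes, and $\fm\asymp1$. Summing over classes and frames, we see that the set in the proposition carries a share $O((k+1)^Qe^{-c'vk})$ of $\sum|w|$. This is less than $1/k$ for large $k$.
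\end{proof}

\subsection{Proof of Proposition \ref{P4}}

\begin{proof}
Put $T_l=2^lb/k$ for $0\le l\le L$, where $L$ is chosen so that $T/2<T_L\le T$. Put also $T_{L+1}=1-2k^{-1/4}$ and $V_l=\log(T_{l+1}/T_l)$.

Fix $l\le L$. Take $\bn$ uniform in $\cN^k$, and condition on the $N^{T_l}$-smooth parts $m_1,\dots,m_k$. The coordinates remain independent. A test function now depends on $n_i$ only if $i\in I$ or $d_i$ has a prime factor above $N^{T_l}$. So Lemma \ref{lowdeg} applies to every $w\in\cW_\theta$, with
\[
D=\Big\lceil k\alpha_l+\frac k{\log^5k}\Big\rceil,\qquad \alpha_l=\frac\theta{kT_l}\le\frac{2^{-l}}C .
\]

If $m_i>N^{k^{-1/4}}$, put $\xi_i=0$. Otherwise let $\xi_i$ be the number of primes in $(N^{T_l},N^{T_{l+1}}]$ that divide $n_i$. In the latter case every such prime has $N/(m_ip)\ge N^{k^{-1/4}}$. By \eqref{rough}, it divides $n_i$ with probability
\[
\frac{\Phi(N/(m_ip),N^{T_l})}{\Phi(N/m_i,N^{T_l})}=\frac{1+O(1/k)}p .
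\]
Thus $\E\xi_i=V_l(1+O(1/k))$. The upper bound in \eqref{rough} shows that two distinct primes $p,p'$ of this range divide $n_i$, with $n_i\ne m_ipp'$, with probability $O(1/(pp'))$. If $n_i=m_ipp'$, then $\xi_i=2$. So we may take $\sigma=\sigma_l=O(V_l)$.

We use Lemma \ref{lowdeg} with $\delta_l=\alpha_l^{1/4}+\log^{-2}k$. When $C$ and $k$ are large,
\[
D\log\frac{2e}{\delta_l}\le k\alpha_l\log\big(2e\alpha_l^{-1/4}\big)+\frac{2k\log(2e\log^2k)}{\log^5k}\le\frac k4\big(\alpha_l^{1/2}+\log^{-4}k\big)\le\frac{k\delta_l^2}4 .
\]
After averaging over the $m_i$, the exceptional event of that lemma carries a share at most $\exp(-k/(4\log^4k))$ of $\sum|w|$. The union of these events over $0\le l\le L$ is therefore negligible.

Suppose that $\bn\in\cG_0$ lies outside this union. By \eqref{heavy}, the number of prime factors of $n_1\cdots n_k$ above $N^{b/k}$ is at least
\[
\big(k-2k^{3/4}\log k\big)\big(1-O(1/k)\big)\sum_{l\le L}V_l-2k\sum_{l\le L}\delta_l\sigma_l .
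\]
Here $\sum_lV_l=\log(k/b)+O(k^{-1/4})$. We have $\sigma_l=O(1)$ for $l<L$, while $\sigma_L=O(\log k)$ and $\alpha_L\le2k^{-1/10}$. Hence $\sum_l\delta_l\sigma_l\ll C^{-1/4}+1/\log k$. The proposition follows on taking $C$ and $k_1$ large.
\end{proof}

\section{Proof of the main theorem}

\subsection{The upper bound for $\rho_k$}

Take any admissible $k$-tuple. Propositions \ref{P1} and \ref{P2}, together with \eqref{sqfree}, give
\begin{align*}
\sum_{n\in\cA}\Lambda(n)^2\,\Omega(\cP(n))&\le kN\fV J\Big(\log(KT)-1+\log\frac\eta T+\log\frac1\eta+O(\eta)\Big)\\
&=kS_0\big(\log K-1+O(\eta)\big).
\end{align*}
We have $S_0>0$ and $K=2k/(\theta-10\eta)$. So for every large $N$ there is $n\in(N,2N]$ with
\[
\Omega(\cP(n))\le k\Big(\log\frac{2k}\theta-1+O(\eta/\theta)\Big).
\]
Choose $\eta$ small in terms of $\theta$ and $\varepsilon$. The required size of $k$ depends only on $\theta$ and $\eta$, and not on the tuple. This proves the first part of Theorem \ref{MAIN}. By Motohashi's theorem the case $\theta=1/2$ is unconditional. \qed

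\subsection{The limit of the sieve}

Put $\lambda=2/\theta$. Take $C$ from Proposition \ref{P4} with $\varepsilon/5$ in place of $\varepsilon$, and put $b=\max(1,C\theta)$. Choose $u_0$, $\delta$ and then $Q$ so that Proposition \ref{P3} applies and each of $\lambda u_0$, $9\delta b/\theta$ and $v$ is at most $\varepsilon/5$.

Let $\bn\in\cG_0$ lie outside the two negligible sets given by these propositions. For $x\ge0$ and $u>0$ we have
\[
x+\lambda u\big(1-\sqrt x\big)_+^2\ge\frac{\lambda u}{1+\lambda u}.
\]
This is clear for $x\ge1$, and for $x<1$ it follows by minimising a quadratic in $\sqrt x$. The right-hand side increases with $u$ and lies in $[0,1]$. Hence
\begin{align*}
v\sum_{j<Q}x_j&\ge v\sum_{j<Q}\frac{\lambda u_j}{1+\lambda u_j}-\frac{\mathcal C(\bn)}\theta\\
&\ge\int_{u_0}^b\frac{\lambda\,du}{1+\lambda u}-v-1-\frac{9\delta b}\theta\ \ge\ \log(\lambda b)-1-\frac{3\varepsilon}5 .
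\end{align*}
Adding the prime factors above $N^{b/k}$, we obtain
\[
\Omega(n_1\cdots n_k)\ge k\Big(\log\frac{2k}\theta-1-\frac{4\varepsilon}5\Big).
\]
So $\bn\notin\cG$. As $\cG\subset\cG_0$ for large $k$, the set $\cG$ is covered by two negligible sets. For $k\ge4$ it follows that
\[
\Big|\sum_{\bn\in\cG}w(\bn)\Big|\le\sum_{\bn\notin\cG}|w(\bn)|\qquad\text{for all }w\in\cW_\theta .
\]

This inequality shows that $\sum_{\cG}w$ is determined by the restriction of $w$ to $\cN^k\setminus\cG$. It is a linear functional of norm at most $1$ on a subspace of $\ell^1(\cN^k\setminus\cG)$. By the Hahn--Banach theorem there is $\phi\colon\cN^k\setminus\cG\to[-1,1]$ such that
\[
\sum_{\bn\in\cG}w(\bn)=\sum_{\bn\notin\cG}\phi(\bn)w(\bn)\qquad\text{for all }w\in\cW_\theta .
\]
Put $\mathcal D=0$ on $\cG$ and $\mathcal D=1+\phi$ elsewhere. This function has all the properties required in the second part of Theorem \ref{MAIN}. \qed

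\begin{remark}
Proposition \ref{P4} is uniform in $\theta$. Using it alone in the last argument, we obtain the second part of Theorem \ref{MAIN} for all $1\le\theta\le k^{1/3}$, with the threshold $k\log(k/\theta)-C'k$ and an absolute constant $C'$. So for fixed $0<\epsilon<1/3$, a weight from $\cW_\theta$ can prove $\rho_k\le(1-\epsilon)k\log k$ only if $\theta\gg k^{\epsilon}$.
\end{remark}

\end{document}
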